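# Entropy, Lyapunov exponents and the dimension of the density of states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the local dimension of the density of states of a one-dimensional Schrödinger operator whose potential is an arbitrary finite-valued ergodic process of entropy $h>0$. At almost every energy $E$ with positive Lyapunov exponent it equals $\min\{1,h/L(E)\}$.

## 1. Introduction

When a random potential takes only finitely many values, its density of states can be a fractal measure, and one would like to know its dimension. Let $\mathcal A\subset\mathbb R$ be finite, let $T$ be the shift on $\Omega=\mathcal A^{\mathbb Z}$, and let $P$ be an ergodic measure of entropy $h$. Consider the operators
$$(H_\omega\psi)(k)=\psi(k+1)+\psi(k-1)+\omega_k\psi(k)$$
on $\ell^2(\mathbb Z)$. The density of states $N$ is the $P$-average of the spectral measure of $\delta_0$. The Lyapunov exponent is given by the Thouless formula $L(z)=\int\log|z-E|\,dN(E)$; see [5] for background. We study the local dimension
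$$d_N(E)=\lim_{r\to0}\frac{\log N([E-r,E+r])}{\log r}.$$

Most published work concerns independent Bernoulli potentials. Halperin bounded the Hölder exponent of $N$ from above (see [19]). Carmona, Klein and Martinelli [4] found a singular component at large coupling, and Martinelli and Micheli [15] proved that $N$ is then purely singular. At small coupling Bourgain obtained Hölder exponents close to $1$ [1], and smoothness for special algebraic couplings [2]. These results rely on independence. At the opposite extreme, exact dimensionality is known for the weakly coupled Fibonacci potential [6], where $h=0$ and $L$ vanishes on the spectrum.

We treat all ergodic measures of positive entropy, with no independence, mixing or arithmetic assumption. The main result (Theorem 3) is that
$$d_N(E)=\min\Big\{1,\frac h{L(E)}\Big\}\qquad\text{for $N$-a.e. $E$ with $L(E)>0$.}\tag{1}$$
The ratio has a simple meaning. The $2n$ symbols around the centre of a localized eigenfunction fix its eigenvalue up to $2^{-2nL}$, and there are about $2^{2nh}$ typical such words. The difficulty is to show that their eigenvalues do not pile up.

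The closest results come from fractal geometry. Hochman [9] and Hochman and Solomyak [11] proved formulas of this kind for self-similar and Furstenberg measures with independent digits, assuming exponential separation. For self-similar measures on the line, that assumption has recently been removed [16]. Jordan and Rapaport [13] allow ergodic digits, but require exponentially separated similarities. Here the digits are dependent, the maps are not uniformly contracting, and they depend on the very point $E$ whose distribution is in question.

We first localize the eigenfunctions (Theorem 1). We then prove that at $N$-almost every energy typical words are exponentially separated (Theorem 2). Finally we apply Hochman's inverse theorem. In this last step independence is replaced by incompressibility: a typical word cannot share a linear amount of information with its continuation. Nothing is claimed on the set $\{L=0\}$, which is empty when $h$ is close to its maximum (Corollary 1).

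Logarithms are to base $2$. We write $\underline d_N$ and $\overline d_N$ for the lower and upper local dimensions. Three quoted theorems are stated in the Appendix.

## 2. No double resonances

From now on $h>0$. For an integer interval $I=(j,k]$ put
$$A_I(z,\omega)=\begin{pmatrix}z-\omega_k&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}z-\omega_{j+1}&-1\\1&0\end{pmatrix},\qquad A_n=A_{(0,n]}.$$
If $H_\omega\psi=z\psi$ and $\Psi_k=(\psi(k+1),\psi(k))$, then $\Psi_k=A_I\Psi_j$. When $L(z)>0$, Oseledets' theorem gives a stable direction $s(z,\omega)$, which depends on the *future* $(\omega_k)_{k\ge1}$, and an unstable direction $u(z,\omega)$, which depends on the *past* $(\omega_k)_{k\le0}$. We identify real directions with unit vectors or with angles modulo $\pi$. The conditional measure given the past is denoted by $P_\omega$.

Let $\check\omega_k=\omega_{1-k}$, let $P^1=P$, and let $P^2$ be the law of $\check\omega$. Both measures have the same $h$, $N$ and $L$. Reversing a word does not change the singular values of its matrix.

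For $A,B\in SL_2(\mathbb R)$ and a unit vector $v$, inserting the projections on $v$ and $v^\perp$ between the factors gives
$$\|AB\|\le|Av|\,\|B\|+\|A\|\,|B^{-1}v|.\tag{2}$$

Call $E\in\mathbb R$ *regular* if $L(E)>0$ and, for $i=1,2$, the law of $s(E,\cdot)$ under $P^i_\omega$ is almost surely non-atomic. The next proof uses the upper envelope theorem in the manner of [18].

**Lemma 1.** *$N$-almost every $E$ with $L(E)>0$ is regular.*

**Proof.** Let $\omega,\omega'$ have the same past and conditionally independent futures. Since $h>0$, the measures $P_\omega$ have no atoms, so the futures differ almost surely. The functions
$$f_n(z)=\tfrac1n\log\|A_n(z,\omega)A_n(z,\omega')^{-1}\|$$
are subharmonic and locally uniformly bounded. For non-real $z$ the stable direction is given by the Weyl function, which determines the half-line potential. Hence $s(z,\omega)\ne s(z,\omega')$ for Lebesgue-almost every $z\in\mathbb C$. By the theorems of Oseledets and Fubini, almost surely $f_n\to2L$ Lebesgue-almost everywhere. Theorem A then gives $\limsup f_n=2L$ outside a polar set. Polar sets are $N$-null, because $\int L\,dN\ge0$ implies that $N$ has finite logarithmic energy.

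On the other hand, suppose that $L(E)>0$, that Oseledets' asymptotics hold at $E$ for both sequences, and that $s(E,\omega)=s(E,\omega')$. Then (2) gives $f_n(E)\to0$. By Fubini, for $N$-a.e. $E$ with $L(E)>0$ the two stable directions differ almost surely. The same argument applies to $P^2$. ∎

**Lemma 2.** *Let $E_0$ be regular, $\lambda=L(E_0)$ and $\varepsilon>0$. There are a closed disc $D$ centred at $E_0$, a constant $c>0$ and an a.e. finite function $n_0(\omega)$ with the following properties. Put $J=D\cap\mathbb R$, and let $I=(j,k]\subset(-n,n]$.*

*(a) If $n\ge n_0(\omega)$ and $z\in D$, then $\log\|A_I(z,\omega)\|\le\lambda|I|+\varepsilon n$.*

*(b) For all $E\in J$ and all unit vectors $v$,*
$$P\big(n\ge n_0,\ \log|A_I(E)v|\le\lambda|I|-\varepsilon n\ \big|\ \omega_x,\ x\le j\big)\le2^{-cn}.$$

**Proof.** (a) Choose $R$ and $D$ so that $f=\max_D\log\|A_R\|$ has integral at most $R(\lambda+\varepsilon/4)$. There are $R$ ways to cut $I$ into blocks of length $R$ and two shorter end pieces. Averaging over them,
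$$\log\|A_I\|\le\frac1R\sum_{j\le x<k}f(T^x\omega)+O(R).$$
By the ergodic theorem the right side is at most $(\lambda+\varepsilon/4)|I|+o(n)$, uniformly in $I$.

(b) At $E_0$ we have $|A_Rv|\,|A_Rs|\ge|\det(v,s)|$, and $-R^{-1}\log|A_Rs|\to\lambda$ boundedly. By regularity, $\sup_vP_\omega(|\det(v,s)|<\eta)\to0$ almost surely as $\eta\to0$. Also $\log|A_Rv|\ge-CR$. Therefore, for $R$ large and then $J$ small,
$$g(\omega)=\min_{E\in J,\,|v|=1}\int\log|A_R(E,\cdot)v|\,dP_\omega$$
has integral at least $R(\lambda-\varepsilon/8)$. By the ergodic theorem we may enlarge $n_0$ so that, for $n\ge n_0$, in one of the $R$ cuttings the sum of $g$ over the starting points of the blocks is at least $\lambda|I|-\varepsilon n/2$. For each cutting, $\log|A_Iv|$ is bounded below by that sum, plus a martingale with bounded increments, minus $O(R)$. Azuma's inequality gives the claim. ∎

Localization now follows by comparing the bad energies of disjoint blocks, as is done for independent potentials in [7, 12].

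**Theorem 1.** *Let $E_0$ be regular, $\lambda=L(E_0)$ and $0<\varepsilon<\lambda/2$. If $J$ is a small enough interval centred at $E_0$, then almost surely $H_\omega$ has pure point spectrum in $J$. Each corresponding eigenfunction satisfies, for some $C$,*
$$C^{-1}2^{-(\lambda+\varepsilon)|k|}\le|\Psi_k|\le C2^{-(\lambda-\varepsilon)|k|}\qquad(k\in\mathbb Z).\tag{3}$$

**Proof.** Apply Lemma 2 to $P^1$ and $P^2$ with $\varepsilon'=\varepsilon/13$. Call $I\subset(-n,n]$ *bad* at $E\in J$ if the Hilbert–Schmidt norm of $A_I(E)$ is at most $2^{\lambda|I|-\varepsilon'n}$. The bad energies of $I$ form $O(n)$ closed intervals, determined by the symbols in $I$.

If two disjoint intervals have a common bad energy, then one of them is bad at an endpoint of a component of the bad set of the other. We estimate this event by Lemma 2(b), for $P^1$ or $P^2$ according to which interval lies to the left. On $\{n\ge n_0\}$, the total probability over all pairs is $O(n^52^{-cn})$. So almost surely, for large $n$, no two disjoint intervals are bad at the same energy.

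Let $\psi\neq0$ be a polynomially bounded solution with $E\in J$. Take $n=2x$ large and $k=\lceil4\varepsilon'n/\lambda\rceil$. By Lemma 2(a) and (2) with $v=\Psi_0/|\Psi_0|$,
$$\|A_{(-k,k]}\|\le2^{\lambda k+\varepsilon'n+o(n)}.$$
Thus $(-k,k]$ is bad, and therefore $(k,n]$ is not. Using (2) with $v=\Psi_x/|\Psi_x|$, we get
$$|\Psi_x|\le\frac{|\Psi_n|\,\|A_{(k,x]}\|+\|A_{(x,n]}\|\,|\Psi_k|}{\|A_{(k,n]}\|}\le2^{-\lambda x+6\varepsilon'n+o(n)}.$$
Negative $x$ are treated in the same way. The lower bound in (3) follows from Lemma 2(a). Schnol's theorem gives pure point spectrum. ∎

A *branch* over $J$ is a compact set $\Omega_*$ of positive measure together with a continuous map $\omega\mapsto(E(\omega),\psi_\omega)\in J\times\ell^2$. We require that $(E(\omega),\psi_\omega)$ be a real normalized eigenpair of $H_\omega$ with $\psi_\omega(0)\ne0$, and that $n_0$ and the constant in (3) be bounded on $\Omega_*$. The *law* $\rho$ of the branch is the image of $P|_{\Omega_*}$ under $E(\cdot)$.

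**Lemma 3.** *The law of a branch satisfies $\rho\ll N$, and $\rho([y-r,y+r])\le Cr^\gamma$ for some $C,\gamma>0$ and all $y,r$. There are countably many branches such that every subset of $J$ which is null for all their laws is $N$-null.*

**Proof.** We have $N|_J=\int\sum\psi(0)^2\delta_E\,dP$, the sum being over normalized eigenpairs with $E\in J$. This gives $\rho\ll N$. A measurable enumeration of the eigenpairs and Lusin's theorem give the last assertion.

On $\Omega_*$, (2), (3) and Lemma 2(a) give $\|A_{(-n,n]}(E(\omega),\omega)\|\le C2^{2\varepsilon n}$. A bound of the same form holds at every $y\in J$ with $|y-E(\omega)|\le2^{-C'n}$, if $C'$ is large. For fixed $y$ and large $n$, this event has probability at most $2^{-cn}$ by Lemma 2(b). ∎

## 3. No close words

In this section we show that the Weyl functions of two different potentials have contact of bounded order at a typical energy. This gives the separation needed later.

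Let $p_n(z,\omega)$ be the upper left entry of $A_n$. It is the characteristic polynomial of $H_\omega$ restricted to $(0,n]$. Put $G_n(z,\omega)=p_{n-1}(z,T\omega)/p_n(z,\omega)$. This function and $p_{n-1}(z,\omega)/p_n(z,\omega)$ are diagonal resolvent entries, so both are bounded by the inverse distance from $z$ to the zeros of $p_n$. The usual continued fraction identity reads
$$G_k-G_j=\frac{p_{k-j-1}(z,T^{j+1}\omega)}{p_j(z,\omega)\,p_k(z,\omega)}\qquad(j<k).\tag{4}$$

Let $\theta>0$ be a small absolute constant, to be fixed below. Call $(E,\omega)$ *$q$-tame* if $|E|\le q$, $\lambda=L(E)\ge1/q$, and for all $n\ge q$:

1. $\log\|A_I(z,\omega)\|\le\lambda|I|+\theta\lambda n$ whenever $I\subset(0,n]$ and $|z-E|\le1/q$;
2. $p_n$ has no zero within $2^{-n^{1/3}}$ of $E$;
3. $\log|p_n(E)|\ge(1-\theta)\lambda n$.

For $N\times P$-a.e. pair with $L(E)>0$ this holds for all large $q$. Indeed, condition 1 is Lemma 2(a), and condition 2 follows from Lemma 3 and the Borel–Cantelli lemma. By Lemma 1, the vector $(p_n,p_{n-1})=A_n(1,0)$ grows at rate $\lambda$. Since $|p_{n-1}/p_n|\le2^{n^{1/3}}$, condition 3 follows.

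For a $q$-tame pair, (4) shows that $G_n(E,\omega)$ converges to a limit $G(E,\omega)$, bounded in terms of $q$. The stable direction is that of $(G,1)$.

**Proposition 1.** *For each $q$ there is $K$ such that the following holds when $t$ is a large enough power of $2$, uniformly in $\omega,\omega'$ with $\omega_1\ne\omega_1'$. The energies $E$ for which $(E,\omega)$ and $(E,\omega')$ are $q$-tame and*
$$|G(E,\omega)-G(E,\omega')|\le2^{-Kt}$$
*are covered by $O(t^2)$ intervals of length $2^{1-t}$.*

**Proof.** Let both pairs be $q$-tame at $E$. Primes refer to $\omega'$, and constants depend only on $q$ and $\mathcal A$. Put $R_k=G_k-G_k'$.

For large $t$, condition 2 gives $|p_j(z)|\ge|p_j(E)|/2$ when $|z-E|\le2^{-t^{3/4}}$ and $q\le j\le4t^2$. Summing (4) over consecutive indices, we find $B\ge1$ such that on this disc
$$|R_k|\le B,\qquad|R_k-R_j|\le B2^{-3\lambda j/2}\qquad(q\le j\le k\le4t^2).\tag{5}$$
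At $z=E$ no upper bound on $k$ is needed. Define $\tau(t)\ge0$ by
$$\max_{|z-E|\le2^{-t}}|R_{t^2}(z)|=B2^{-\tau(t)}.$$

*Step 1: $\tau(t)\le t^{3/2}$ for large $t$.* Call a pair $(k,t)$, with $t$ real, *flat* if the polynomial $p_kp_k'R_k$ is bounded by $2^{\lambda k}$ on $|z-E|\le2^{-t}$. If $\tau(t)>t^{3/2}$, then (5) and condition 1 show that $(k,t)$ is flat for $k=\lfloor2t^{3/2}/(3\lambda)\rfloor$.

We claim that if $(k,t)$ is flat and $k,t$ exceed a suitable constant $t_*$, then $(k',t/2+2)$ is flat, where $k'=\lfloor2k/5\rfloor$. Let $r=2^{-t/2}$. The three circles theorem with radii $2^{-t}<r<1/q$ gives
$$\log|p_kp_k'R_k|\le(2-0.49+2\theta)\lambda k\qquad\text{on }|z-E|\le r.$$
Apply Theorem B to $p_k,p_k',p_{k'},p_{k'}'$, each divided by its value at $E$. By conditions 1 and 3, there is a circle about $E$, of radius between $r/4$ and $r$, on which
$$\log|p_j|,\ \log|p_j'|\ge\lambda j-C\theta\lambda k\qquad(j=k,k'),$$
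with $C$ absolute. On this circle $|R_k|\le2^{-(0.49-C'\theta)\lambda k}$, and (4) gives $|R_k-R_{k'}|\le2^{1-2\lambda k'+C'\theta\lambda k}$, with $C'$ absolute. We fix $\theta$ so small that these bounds imply
$$|R_{k'}|\le2^{-0.45\lambda k}\quad\text{and}\quad|p_{k'}p_{k'}'R_{k'}|\le2^{\lambda k'}$$
on the circle. The maximum principle proves the claim.

Iterate the claim until the second entry drops below $t_*$. This takes at most $\log t$ steps. Since $\log(5/2)<3/2$, the final value of $k$ tends to infinity with $t$. So if Step 1 failed for arbitrarily large $t$, we would obtain functions $R_k$ tending to zero on circles with bounded real centres and radii between $2^{-t_*}$ and $1$. But all the $R_k$ form a normal family off a fixed real interval, and they equal $(\omega_1-\omega_1')z^{-2}+O(z^{-3})$ at infinity. A limit would be nonzero and would vanish on an arc, which is impossible.

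*Step 2: $\tau(t)\le K_0t$ along powers of $2$.* Apply the three circles theorem to $R_{4t^2}/B$ with radii $2^{-2t}<2^{-t}<2^{-t^{3/4}}$. Together with (5) it gives
$$2^{-\tau(t)}\le2^{-(1-t^{-1/4})\tau(2t)/2}+2^{-3\lambda t^2/2}.$$
By Step 1 the last term is at most half of the left side. Hence
$$\frac{\tau(2t)}{2t}\le\frac1{1-t^{-1/4}}\cdot\frac{\tau(t)+1}t.$$
The errors are summable along powers of $2$, and Step 1 bounds the initial value.

*Step 3.* If $|G-G'|\le2^{-Kt}$ at $E$, then $E$ belongs to $\{x\in\mathbb R:|R_{t^2}(x)|\le2^{1-Kt}\}$. This set has $O(t^2)$ components. Suppose the component of $E$ is longer than $2^{1-t}$. It then contains a segment of length $2^{-t}$ with endpoint $E$. The two constants theorem, in the disc of radius $2^{1-t}$ slit along this segment, gives $\tau(t)\ge c(Kt-1)$ with $c>0$ absolute. For large $K$ this contradicts Step 2. ∎

Proposition 1 plays the role of the higher order transversality used for parametric families in [9].

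**Theorem 2.** *For $N$-a.e. $E$ with $L(E)>0$ and every $\varepsilon>0$ there are $C_1$ and sets $\Omega_\ell$, determined by the coordinates up to $\ell$, such that $P(\Omega_\ell)\to1$ and the following holds. For almost every past and every direction $v$, at most $2^{\varepsilon\ell}$ words $\omega_1\dots\omega_\ell$ satisfy*
$$\omega\in\Omega_\ell,\qquad\operatorname{dist}\big(u(E,T^\ell\omega),v\big)\le2^{-C_1\ell}.$$

**Proof.** Fix $q$ and the law $\rho$ of a branch. Call a time $k$ *tame* if $E$ and the sequence $(\omega_k,\omega_{k-1},\dots)$ form a $q$-tame pair. Then $u(E,T^k\omega)$ is the direction of $(1,G)$, with $G$ computed for that sequence.

Given a past, call $E$ *$\ell$-exceptional* if there are two continuations of length $\ell$ whose last difference is at a time tame for both, and whose unstable directions at time $\ell$ are within $2^{1-C_1\ell}$. After the last difference both directions are moved by the same matrices, which change distances by a factor $2^{O(\ell)}$. Let $t$ be a power of $2$ between $C'\ell$ and $2C'\ell$. If $C_1$ is large compared with $C'$, then Proposition 1 and Lemma 3 bound the $\rho$-measure of the $\ell$-exceptional set by
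$$|\mathcal A|^{2\ell}\,O(t^22^{-\gamma t}).$$
This is summable in $\ell$ when $C'$ is large. By Fubini and Lemma 3, for $N$-a.e. $E$ with $L(E)>0$ and every $q$ there is $C_1$ such that the probability that $E$ is $\ell$-exceptional tends to zero.

Fix such an $E$ and $\delta>0$. Choose $q$ so that a given time is tame with probability greater than $1-\delta$. Let $\Omega_\ell$ be the event that $E$ is not $\ell$-exceptional and at most $\delta\ell$ times in $(0,\ell]$ are not tame. Then $P(\Omega_\ell)\to1$. Two words counted in the statement must coincide if they have the same non-tame times and the same letters at those times. So their number is at most $\sum_{j\le\delta\ell}\binom\ell j|\mathcal A|^j$, which is at most $2^{\varepsilon\ell}$ for small $\delta$. ∎

## 4. Dimension via entropy and Lyapunov exponent

### 4.1. Preliminaries

Fix a regular energy $E_0$ at which Theorem 2 holds for $P^1$ and $P^2$. Put $\lambda=L(E_0)$. Unless another energy is indicated, $A_k$, $s$ and $u$ are taken at $E_0$. Define
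$$X=\cot(s-u),\qquad\sigma_k=2\log|A_ku|.$$
In the frames $(u,u^\perp)$ the matrices are triangular, so
$$X=c_k+2^{-\sigma_k}X\circ T^k,\tag{6}$$
where $c_k$ and $\sigma_k$ depend only on the coordinates up to $k$. The function $\sigma_k$ is a Birkhoff sum of $\sigma_1$, whose mean is $2\lambda$. Fix an integer $C_0$ larger than $2\log\|A_1(E,\omega)\|$ for all $\omega$ and $|E-E_0|\le1$.

We shall see that at small scales an eigenvalue looks like a linear combination of two copies of $X$, one for each side of the eigenfunction. Call $\beta\in\mathbb R$ *admissible* if for every $\eta>0$ and all large $m$ there are sets of pasts $B^1,B^2$ with $P^i(B^i)>1-\eta$ such that
$$P^1_{\omega^1}\times P^2_{\omega^2}\big(a^1X^1+a^2X^2\in V\big)\le\eta.$$
Here $X^i$ is $X$ on the $i$-th factor. The inequality is required for all $\omega^i\in B^i$, all $a^i\in(2^{-C_0},1]$, and all unions $V$ of at most $2^{\beta m}$ intervals of length $2^{-m}$. Let $\alpha\ge0$ be the supremum of the admissible numbers. Every $\beta<\alpha$ is admissible.

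We write $[x]_t$ for the dyadic interval of length $2^{-t}$ containing $x$. The letters $H$ and $I$ denote Shannon entropy and mutual information, and $H(\mu;m)$ is the entropy of $[x]_m$ under $\mu$. As in [10], entropy will be added up scale by scale, using
$$\sum_{t=t_1}^{t_2}H([\xi]_{t+m}\mid[\xi]_t)=mH([\xi]_{t_2}\mid[\xi]_{t_1})+O(m^2).\tag{7}$$

Let $M\to\infty$ along a sequence of integers, and put $n=\lceil M/\lambda\rceil$. A sequence of probability measures $Q=Q_M$ on $\operatorname{supp}P^1\times\operatorname{supp}P^2$ is *incompressible* if:

* **(Q1)** $\max_{k\le n}\big|\sum_{x<k}f(T^x\omega^i)-k\int f\,dP^i\big|=o(M)$, uniformly $Q$-almost surely, for $i=1,2$ and each $f\in\mathcal C$;
* **(Q2)** the pair of words $\omega^1_{(0,n]},\omega^2_{(0,n]}$ has entropy at least $2hn-o(M)$.

Here $\mathcal C$ is a fixed countable family of bounded functions containing all those to which (Q1) is applied below. None of them depends on $Q$, and their parameters can be taken rational.

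A *clock* is an increasing sequence of $Q$-partitions $\mathcal F_t$, $t_0\le t\le M$, with $t_0\le M/2$. The atoms of $\mathcal F_t$ are disjoint cylinders which specify words $\omega^i_{(0,k^i_t]}$, $i=1,2$. We require $k_t^i\le n$ and $k^i_{t+C_0}>k^i_t$. A clock also carries coefficients $a_t^i\in(2^{-C_0},1]$, constant on atoms. Put
$$X_t^i=X(T^{k_t^i}\omega^i),\qquad Z_t=a_t^1X_t^1+a_t^2X_t^2.$$
Let $\overline Q$ be the product of $Q$ with the uniform distribution of $t$. Each value of $k_t^i$ occurs for at most $C_0$ values of $t$, so (Q1) gives
$$\overline Q(T^{k_t^i}\omega^i\in B)\le CP^i(B)+o(1)\qquad(1_B\in\mathcal C),\tag{8}$$
with $C$ depending only on $\lambda$ and $C_0$.

**Lemma 4.** *Let $\beta<\alpha$, $\eta>0$ and $K\ge1$, and let $m$ be large in terms of these. Consider an incompressible sequence with a clock, real variables $\xi_t$, discrete variables $\Gamma_t$ and events $\mathcal O_t$. Suppose that on the intersection of $\mathcal O_t$ with any atom of $\mathcal F_t$, the variable $\Gamma_t$ takes at most $K$ values and $2^t\xi_t-Z_t$ stays in $K$ intervals of length $2^{-m}$. Then*
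$$\overline Q\Big(Q\big([\xi_t]_{t+m}\mid\Gamma_t\big)\ge2^{-\beta m}\Big)\le\eta+\overline Q(\mathcal O_t^c)+o(1).$$
*The inner expression is the conditional probability of the observed dyadic interval.*

**Proof.** We may assume $\beta\ge0$. For each value of $\Gamma_t$, at most $2^{\beta m}$ intervals have conditional probability at least $2^{-\beta m}$. So on $\mathcal O_t$ the event in question implies $Z_t\in V_t$, where $V_t$ depends only on the atom and consists of at most $2K^22^{\beta m}$ intervals of length $2^{-m}$. Fix $\beta'\in(\beta,\alpha)$. For large $m$, the $2^{2-m}$-neighbourhood of $V_t$ is covered by $2^{\beta'm}$ such intervals.

Let $\eta'$ be small, and take the sets $B^i$ associated with $\beta',\eta',m$. Choose $R$ and a function $X_R$ of $\omega_{(-R,R]}$ such that $P^i(|X-X_R|>2^{-m})\le\eta'^2$ for $i=1,2$. For $R'>R$, let $\Pi^i$ be the $R'$-step Markov approximation of $P^i$, and put $\Pi=\Pi^1\times\Pi^2$. Let $\widetilde B^i$ consist of the pasts in $B^i$ for which:

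* $P^i_\omega(|X-X_R|>2^{-m})\le\eta'$;
* the laws of the next $R$ symbols under $P^i_\omega$ and $\Pi^i_\omega$ are within $\eta'$ in total variation.

By martingale convergence, $P^i(\widetilde B^i)\ge1-3\eta'$ for large $R'$.

Let $\mathcal E_t$ be the event that $\sum_ia_t^iX_R(T^{k_t^i}\omega^i)$ is within $2^{1-m}$ of $V_t$. Suppose an atom has $k_t^i\ge R'$ and contains a point with $T^{k_t^i}\omega^i\in\widetilde B^i$, for both $i$. By admissibility, the conditional $\Pi$-probability of $\mathcal E_t$ on this atom is at most $5\eta'$. By (8), the other atoms have $\overline Q$-probability $O(\eta')+o(1)$.

It remains to pass from $\Pi$ to $Q$. By (Q1) and (Q2), the relative entropy of $Q$ with respect to $\Pi$ on pairs of words of length $n$ is at most
$$2n(h_{R'}-h)+o(M),$$
where $h_{R'}$ is the entropy of $\Pi^i$. The next $R$ symbols on both sides after an atom of $\mathcal F_t$ are determined by $\mathcal F_{t+C_0R}$. Apply the chain rule along each residue class of $t$ modulo $C_0R$. It shows that the conditional relative entropy of these symbols has $\overline Q$-mean $O(R(h_{R'}-h))+o(1)$. Since $h_{R'}\to h$, Pinsker's inequality gives $\overline Q(\mathcal E_t)=O(\eta')+o(1)$ for large $R'$. Finally, (8) lets us replace $X_R$ by $X$, and we obtain $\overline Q(Z_t\in V_t)=O(\eta')+o(1)$. ∎

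### 4.2. A lower bound for the linear model

We follow the strategy of [9], with a linearization as in [11]. The uniformity across scales, which there comes from self-similarity, comes here from the extremality of $\alpha$.

**Proposition 2.** *We have $\alpha\ge\min\{1,h/\lambda\}$.*

**Proof.** Suppose that $\alpha<1$ and $\kappa=h-\alpha\lambda>0$. Take $C_1$ and $\Omega_\ell$ from Theorem 2 with $\varepsilon=\kappa/4$, for each of $P^1,P^2$. Take $n_0$ from Lemma 2 with $\varepsilon=\lambda/2$. Put
$$\ell=\lfloor M/C_2\rfloor,\qquad t_1=\lceil(2\lambda+\kappa/2)\ell\rceil.$$
The large constant $C_2$ is specified in Step 2. In particular $t_1\le M/2$.

*Step 1: an extremal sequence.* With $P^i$-probability tending to one, $\omega$ has the following properties, in which case we call it *typical*:

* it satisfies the estimates in (Q1), and $P^i_\omega(\omega_{(0,n]})\le2^{-hn+o(M)}$;
* $P^i(\omega_{(0,\ell]})\ge2^{-h\ell-o(M)}$ and $P^i(\omega_{(\ell,n]})\ge2^{-h(n-\ell)-o(M)}$;
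* $\omega\in\Omega_\ell$, $\ |X(T^\ell\omega)|\le M$ and $n_0(T^\ell\omega)\le\sqrt M$;
* $|A_k(T^\ell\omega)\,s(T^\ell\omega)|\le2^{-0.9\lambda k}$ for all $k\ge\sqrt M$.

At stage $j$ of the construction, we read $o(M)$ as $M/j$ and use only the first $j$ functions of $\mathcal C$.

The number $\alpha+1/j$ is not admissible. So its defining property fails for some $\eta_j>0$ and arbitrarily large values $M$ of $m$. Choose for $B^i$ the pasts given which $\omega$ is typical with probability at least $1-\eta_j/4$. We obtain two pasts, coefficients $a^i$ and a set $V$. Let $Q$ be $P^1_{\omega^1}\times P^2_{\omega^2}$, conditioned on both sequences being typical and on
$$\xi:=a^1X^1+a^2X^2\in V.$$
The density of $Q$ is at most $2/\eta_j$, which is $2^{o(M)}$ if $M=M_j$ grows fast enough. Hence $Q$ is incompressible, and $H([\xi]_M)\le\alpha M+o(M)$. From now on the two pasts are fixed and entropies refer to $Q$.

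For $0\le t\le M$ let $k_t^i$ be the first $k\ge0$ with $a^i2^{-\sigma_k(\omega^i)}\le2^{-t}$. Put $a_t^i=2^ta^i2^{-\sigma_k(\omega^i)}$ for this $k$. This defines a clock, and by (6) the variable $2^t\xi-Z_t$ is constant on atoms. Let
$$\mathcal O_t=\{|X_t^1|\le K',\ |X_t^2|\le K'\}.$$
By (8) its complement has small $\overline Q$-probability when $K'$ is large. Lemma 4 with $\Gamma_t=[\xi]_t$, together with (7), shows that $\xi$ has entropy at least $\alpha$ per scale on each of $[0,t_1]$ and $[t_1,M]$, up to $o(M)$. Comparing with the upper bound, we get
$$H([\xi]_{t_1})=\alpha t_1+o(M),\qquad H([\xi]_M)=\alpha M+o(M).\tag{9}$$

*Step 2: the first $\ell$ symbols are visible at fine scales.* Let $W$ be the pair of words $\omega^i_{(0,\ell]}$. Let $Y=(Y^1,Y^2)$ with $Y^i=s(T^\ell\omega^i)\in[0,\pi)$. By (6), $\xi=F_W(Y)$, where
$$F_W(y)=\sum_ia^i\big(c^i_\ell+2^{-\sigma_\ell^i}\cot(y^i-u_W^i)\big),\qquad u_W^i=u(T^\ell\omega^i).$$
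The last typicality condition shows that the words $\omega^i_{(\ell,n]}$ determine $[Y]_M$ up to boundedly many possibilities. These words have joint entropy at most $2h(n-\ell)+o(M)$, and $H(W)\le2h\ell+o(M)$. So (Q2) gives
$$H(W\mid[Y]_M)=2h\ell+o(M),\qquad I(W;[Y]_M)=o(M).\tag{10}$$

Suppose another value $W'$ occurs under $Q$ with the same $[Y]_M$ and $[\xi]_M$. The partial derivatives of $F_{W'}$ on this cell have modulus at most $1$, so
$$|F_W(Y)-F_{W'}(Y)|\le3\cdot2^{-M}.\tag{11}$$
Assume that $\operatorname{dist}(u_W^1,u_{W'}^1)>2^{-C_1\ell}$. For fixed $W,W',Y^2$, the function
$$g(y)=\sin(y-u^1_W)\sin(y-u^1_{W'})\,(F_W-F_{W'})(y,Y^2)$$
is a quadratic form in $(\cos y,\sin y)$. It satisfies
$$|g(u_W^1)|=a^12^{-\sigma^1_\ell}|\sin(u_W^1-u_{W'}^1)|\ge2^{-C_3\ell},$$
with $C_3$ independent of $C_2$. Hence (11) confines $Y^1$ to two arcs of length $O(2^{-(M-C_3\ell)/2})$.

If $\omega^1$ is typical, $k\ge\sqrt M$, and $Y^1$ is within $2^{-C_0k}$ of a direction $v$, then $|A_k(T^\ell\omega^1)v|\le2$. So Lemma 2(b) applies to the centres of the two arcs. Under the unconditioned product measure, given $W$ and $Y^2$, the event that $\omega^1$ is typical and $Y^1$ lies in these arcs has probability $O(2^{-c(M-C_3\ell)})$. The same argument applies with the two sides exchanged. Choose $C_2$ so that this bound remains exponentially small after summing over the $|\mathcal A|^{2\ell}$ values of $W'$.

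Since $Q$ has density $2^{o(M)}$, with $Q$-probability tending to one every such $W'$ has $\operatorname{dist}(u^i_W,u^i_{W'})\le2^{-C_1\ell}$ for both $i$. By Theorem 2,
$$H(W\mid[Y]_M,[\xi]_M)\le\kappa\ell/2+o(M).$$
Together with (9) and (10) this gives
$$H([\xi]_M\mid[\xi]_{t_1},[Y]_M)\ge2h\ell-\kappa\ell/2-\alpha t_1-o(M)\ge\kappa\ell-o(M).\tag{12}$$

*Step 3: linearization.* The numbers $-\partial_iF_W(Y)$ are of the form $2^{-2\lambda\ell+o(M)}$. Round them to integer powers $D^i$ of $2^{1/M}$, and put $\Delta=(D^1,D^2)$. Then $H(\Delta)=O(\log M)$. For $t\ge t_1$, let $Y_t$ be the pair of dyadic intervals of $Y^i$ at levels $t+1+\lceil\log D^i\rceil$, with left endpoints $y_t^i$. Define
$$S_t=F_W(y_t),\qquad U_t=-\sum_iD^i(Y^i-y_t^i)\in[-2^{-t},0].$$
These intervals are exponentially short, and $|X(T^\ell\omega^i)|\le M$. Hence, uniformly in $t$,
$$\xi=S_t+U_t+o(2^{-t}).\tag{13}$$

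Put $\mathcal G_t=(\Delta,Y_t,[S_t]_t)$. Let $\mu$ and $\nu$ be the conditional laws of $2^tU_t$ and $2^tS_t$ given $\mathcal G_t$. Each lives on an integer translate of $[0,1]$. Let $\mathbf E$ denote the average over $\mathcal G_t$ and $t\in[t_1,M]$, followed by the limit $M\to\infty$. We pass to a subsequence along which the countably many limits needed exist. We claim:

* **(a)** $\mathbf EH(\mu*\nu;m)\le\alpha m+O(1)$.
* **(b)** $\mathbf EH(\nu;m)\ge\kappa m/C_2-O(1)$.
* **(c)** Given $\beta<\alpha$ and $\eta>0$, for all large $m'$ and every $j\ge0$,
$$\mathbf E\,\mu\big\{x:\mu([x]_{j+m'})\ge2^{-\beta m'}\mu([x]_j)\big\}\le\eta.$$

To prove (a), note that $S_t$ is a function of $(W,\Delta,Y_t)$. The chain rule and (10) give
$$\sum_tI(W;Y_{t+m}\mid\mathcal G_t)\le\sum_tI(W;Y_{t+m}\mid\Delta,Y_t)\le mI(W;[Y]_M\mid\Delta)=o(M).$$
By Pinsker's inequality, the conditional law of $(W,Y_{t+m})$ given $\mathcal G_t$ is on average within $o(1)$ of a product in total variation. Given $\mathcal G_t$, the first variable determines $S_t$, and the second determines $U_t$ up to $2^{-t-m}$. By (13), $H(\mu*\nu;m)$ therefore differs on average by $O(1)$ from $H([\xi]_{t+m}\mid\mathcal G_t)$. The latter is at most $H([\xi]_{t+m}\mid[\xi]_t)+O(1)$, because $\mathcal G_t$ leaves boundedly many possibilities for $[\xi]_t$. Now use (7) and (9).

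For (b), observe that $(\Delta,[Y]_M)$ determines $Y_t$, and determines $U_t$ up to $2^{-t-m}$. Thus
$$H([S_t]_{t+m}\mid\mathcal G_t)\ge H([\xi]_{t+m}\mid[\xi]_t,[Y]_M,\Delta)-O(1).$$
Sum over $t$, and use (7), (12) and $H(\Delta)=o(M)$.

For (c), consider an atom of $\mathcal F_{t+j}$ intersected with $\mathcal O_{t+j}$. On this set $W$ is constant, since $t\ge t_1$ forces $k_t^i>\ell$. By (6), each $Y^i$ stays in an arc of length $O(K')2^{-t-j}/D^i$. So $\Delta$, $Y_t$ and $S_t$ take a number of values bounded in terms of $K'$. By (13) the same holds for $[U_t]_{t+j}$, and $2^{t+j}U_t-Z_{t+j}$ stays within $o(1)$ of boundedly many points. Apply Lemma 4 at index $t+j$ to the variable $U_t$, with $\Gamma=(\mathcal G_t,[U_t]_{t+j})$ and $K'$ large. The bounds do not depend on $j$, so neither does the threshold for $m'$.

*Step 4: the inverse theorem.* Taking $j=0$ and $m'=m$ in (c) gives $\mathbf EH(\mu;m)\ge\alpha m-o(m)$. We always have $H(\mu*\nu;m)\ge H(\mu;m)-O(1)$. By (a), therefore,
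$$\mathbf E\,|H(\mu*\nu;m)-H(\mu;m)|=o(m),\qquad\mathbf EH(\mu;m)\le\alpha m+O(1).\tag{14}$$

Fix $0<\varepsilon<\min\{1/2,\,1-\alpha,\,\kappa/(5C_2)\}$. Choose $j$ uniformly in $\{1,\dots,m\}$ and $x$ according to $\mu$, and include these choices in $\mathbf E$. Let $e=e_{j,m'}(\mu,x)$ be the normalized component entropy defined in the Appendix. By (c), $\mathbf E(\beta-e)^+\le\eta$. By (7) and (14), $\mathbf Ee\le\alpha+O(m'/m)$. So the probability that $e>1-\varepsilon$ is at most
$$\frac{\alpha-\beta+\eta+O(m'/m)}{1-\varepsilon-\alpha}.$$
Choose $\beta$ and $\eta$, and then $m'$, so that this is at most $\varepsilon$ for all large $m$.

Apply Theorem C with these $\varepsilon$ and $m'$. By (14), its hypothesis holds with probability tending to one as $m\to\infty$. The bound just obtained shows that the set $\mathcal I$ in its conclusion has mean cardinality at most $2\varepsilon m$. By (7),
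$$H(\nu;m)\le|\mathcal I|+3\varepsilon m+O(m').$$
Hence $\mathbf EH(\nu;m)\le5\varepsilon m+o(m)$, which contradicts (b). ∎

### 4.3. Dimension of the density of states

**Theorem 3.** *Let $P$ be an ergodic measure on $\mathcal A^{\mathbb Z}$ with entropy $h>0$. For $N$-almost every $E$ with $L(E)>0$, the local dimension exists and*
$$d_N(E)=\min\Big\{1,\frac h{L(E)}\Big\}.$$

**Remark.** Since $N$ determines $L$, the density of states determines the entropy whenever $N(L\ge h)>0$. In that case $h$ is the essential supremum of $d_NL$ on $\{L>0\}$.

**Proof.** Let $E_0$ and $\lambda$ be as in Section 4.1. We show that on a small enough interval $J$ around $E_0$, both $\underline d_N$ and $\overline d_N$ are $N$-a.e. as close as we wish to $\min\{1,h/\lambda\}$. This suffices, because measurable functions are approximately continuous at $N$-almost every $E_0$.

By Lemma 3 we may work with the law $\rho$ of a branch over $J$. Since $\rho\ll N$, the two measures have the same lower and upper local dimensions $\rho$-a.e.

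If $\phi,\psi$ solve the equation with the same potential on $(0,k]$, at energies $E,E'$, then Green's identity reads
$$\det(\Phi_k,\Psi_k)-\det(\Phi_0,\Psi_0)=(E-E')\sum_{x=1}^k\phi(x)\psi(x).\tag{15}$$
Put $\omega^1=\omega$ and $\omega^2=\check\omega$. Let $\Psi^1_k$ and $\Psi_k^2$ be the vectors associated with $\psi_\omega(x)$ and $\psi_\omega(1-x)$. Suppose $\omega,\omega'\in\Omega_*$ agree on $(-k^2,k^1]$. Adding (15) for the two sides, the terms at $0$ cancel. By (3) and the continuity of the branch, we obtain
$$(1+o(1))\,(E(\omega)-E(\omega'))=\sum_i\det\big(\Psi^i_{k^i},\Psi'^{\,i}_{k^i}\big),\tag{16}$$
uniformly as $\min\{k^1,k^2\}\to\infty$.

*Upper bound.* If $\omega,\omega'\in\Omega_*$ agree on $(-n,n]$, then (3) and (16) give $|E(\omega)-E(\omega')|\le C2^{-2(\lambda-\varepsilon)n}$. For a.e. $\omega\in\Omega_*$, the intersection of this cylinder with $\Omega_*$ has measure $2^{-2hn+o(n)}$. This follows from the Shannon–McMillan–Breiman theorem and martingale convergence. Hence $\overline d_\rho\le h/(\lambda-\varepsilon)$ almost everywhere. The bound $\overline d_\rho\le1$ holds a.e. for every finite measure on the line.

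*Lower bound.* Let $0<\beta<\beta'<\min\{1,h/\lambda\}$, so that $\beta'<\alpha$ by Proposition 2. Choose $\eta>0$ with $(1-3\eta)\beta'>\beta$. Choose $K'$ so that (8) bounds the probability of $\max_i|X_t^i|>K'$ by $\eta/2+o(1)$. Take $m$ from Lemma 4 for $\beta'$, $\eta$ and $K=4K'+10$. The parameter $\varepsilon$ of Theorem 1 and the interval $J$ are chosen after these.

Suppose that $\underline d_N<\beta$ on a subset of $J$ of positive measure. By Lemma 3 and Egorov's theorem, there is a branch with $\underline d_\rho<\beta$ almost everywhere, on which the ergodic theorem for each $f\in\mathcal C$ and the Shannon–McMillan–Breiman theorem hold uniformly. The set
$$V_M=\{y:\rho([y-2^{-M},y+2^{-M}])\ge2^{-\beta M}\}$$
is covered by $O(2^{\beta M})$ dyadic intervals of level $M$. By the Borel–Cantelli lemma, $\rho(V_M)\ge M^{-2}$ for infinitely many $M$. For these $M$, let $Q$ be the law of $(\omega^1,\omega^2)$ conditioned on $\omega\in\Omega_*$ and $E(\omega)\in V_M$. This sequence is incompressible, and
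$$H([E]_M)\le\beta M+O(1).\tag{17}$$

We next construct a clock. Let $\ell=\lceil\sqrt\varepsilon\,n\rceil$. In each cylinder over $(-\ell,\ell]$ that meets $\Omega_*$, choose a point of $\Omega_*$, with eigenpair $(E^\circ,\psi^\circ)$. For $\omega$ in this cylinder put
$$\Phi_k^i=A_k(E^\circ,\omega^i)\Phi_0^i,\qquad\Phi_0^i\perp\Psi_0^{\circ i},\quad\det(\Phi_0^i,\Psi_0^{\circ i})=1.$$
For $\omega\in\Omega_*$ and $k\le n$, identity (15), Lemma 2(a) and (3) give
$$\det(\Phi_k^i,\Psi_k^i)=1+o(1)+O\big(n2^{-2(\lambda-\varepsilon)\ell+2\varepsilon n}\big)=1+o(1),\tag{18}$$
provided $\sqrt\varepsilon<\lambda-\varepsilon$. In particular $|\Phi_k^i|\ge c2^{(\lambda-\varepsilon)k}$.

Put $t_0=\lceil3\lambda\ell\rceil$. For $t_0\le t\le M$, let $k_t^i$ be the first $k$ with $|\Phi_k^i|^2\ge2^t$, and put $a_t^i=2^t|\Phi_k^i|^{-2}$ for this $k$. For small $\varepsilon$ we have $\ell<k_t^i\le n$, and this defines a clock.

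Let $\widehat X_t^i$ be the cotangent of the angle from $\Phi_k^i$ to $\Psi_k^i$ at $k=k_t^i$. With $v=\Phi_k^i/|\Phi_k^i|$, (18) says that
$$\Psi_k^i=(1+o(1))\,|\Phi_k^i|^{-1}\big(\widehat X_t^iv+v^\perp\big).$$
Define
$$\mathcal O_t=\{|X_t^i|\le K'\ \text{ and }\ |\widehat X_t^i-X_t^i|\le2^{-m}\ \text{ for }i=1,2\}.$$
For two points of $\mathcal O_t$ in the same atom, (16) becomes
$$2^t(E-E')=\sum_ia_t^i\big(\widehat X_t^i-\widehat X_t'^{\,i}\big)+o(1).$$
So the hypotheses of Lemma 4 hold for $\xi_t=E$ and $\Gamma_t=[E]_t$.

We must check that $\overline Q(\mathcal O_t^c)\le\eta+o(1)$ when $\varepsilon$ and $J$ are small. Given $\delta>0$, choose $R$ large so that $\int\log\|A_R\|\,dP\le R(\lambda+\delta)$. We also require that, outside probability $\delta$, the direction $s$ is contracted by $2^{-\lambda R/2}$ in $R$ steps forward, and $u$ is contracted by the same factor in $R$ steps backward. The numbers
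$$\log\frac{|\Psi^i_{k+R}|}{|\Psi^i_k|}+\log\|A_R(E,T^k\omega^i)\|$$
are nonnegative. By (3) and (Q1), their average over $k\le n$ is at most $R(\varepsilon+2\delta)+o(1)$ if $J$ is small. By Markov's inequality they are at most $\lambda R/4$, except for a proportion $O(\varepsilon+\delta)$ of the $k$.

After discarding a further proportion $\delta+o(1)$, the direction $s(T^k\omega^i)$ is contracted as above, and so $\|A_R(E,T^k\omega^i)\|\ge2^{\lambda R/4}$. For the remaining $k$, the unit vector $w=\Psi_k^i/|\Psi_k^i|$ has image of length at most $1$ under $A_R(E,T^k\omega^i)$, and at most $2$ under $A_R(E_0,T^k\omega^i)$. Therefore
$$|\det(w,s(T^k\omega^i))|\le2^{1-\lambda R/2}.$$
The same argument with inverse matrices, using the lower bound on $|\Phi_k^i|$, compares the direction of $\Phi_k^i$ with $u(T^k\omega^i)$. Take $\delta$ small, $R$ large in terms of $m$ and $K'$, and then $\varepsilon$ and $J$ small. Since each $k$ equals $k_t^i$ for at most $C_0$ values of $t$, the required bound follows.

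Lemma 4 now shows that $H([E]_{t+m}\mid[E]_t)$ has average at least $(1-2\eta)\beta'm-o(1)$. By (7),
$$H([E]_M)\ge(1-2\eta)(1-3\sqrt\varepsilon)\beta'M-o(M).$$
For small $\varepsilon$ this contradicts (17). ∎

When the entropy is large, the restriction on the Lyapunov exponent disappears.

**Corollary 1.** *For each $\mathcal A$ with at least two elements there is $h_0<\log|\mathcal A|$ with the following property. For every ergodic measure with $h>h_0$, the Lyapunov exponent is positive everywhere, and $d_N=\min\{1,h/L\}$ holds $N$-almost everywhere.*

**Proof.** Apply the uniform positivity and large deviation estimates for independent potentials [3] to the uniform measure on $\mathcal A$. They give $c,C>0$ such that, for $|E|\le2+\max_{a\in\mathcal A}|a|$, at most $C|\mathcal A|^n2^{-cn}$ words of length $n$ have $\|A_n(E)\|\le2^{cn}$. If $h>\max\{0,\log|\mathcal A|-c\}$, the $P$-probability of these words tends to zero by the Shannon–McMillan–Breiman theorem. Hence $L(E)\ge c$. All other energies lie outside the spectrum, where $L>0$. ∎

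This applies in particular to the strictly ergodic subshifts of nearly maximal entropy constructed in [8].

## 5. Appendix: potential theory and Hochman's theorem

**Theorem A (Brelot–Cartan [17, Section 3.4]).** *Let $f_n$ be subharmonic and locally uniformly bounded above in $\mathbb C$. Then $\limsup f_n$ coincides outside a polar set with its upper semicontinuous regularization, which is subharmonic or identically $-\infty$.*

In Lemma 1 we combine this with the fact that subharmonic functions which agree Lebesgue-almost everywhere agree everywhere.

**Theorem B (minimum modulus [14, Chapter I, Theorem 11]).** *Let $f$ be holomorphic in $|z|\le2er$ with $f(0)=1$, and let $0<\eta<3e/2$. In $|z|\le r$, outside discs whose radii sum to at most $4\eta r$,*
$$\log|f(z)|\ge-\Big(2+\ln\frac{3e}{2\eta}\Big)\log\max_{|w|\le2er}|f(w)|.$$

For four functions and $\eta=1/100$, some circle about $0$ of radius between $r/4$ and $r$ avoids all the exceptional discs.

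For a probability measure $\mu$, let $e_{j,m'}(\mu,x)\in[0,1]$ be $1/m'$ times the entropy, at dyadic level $j+m'$, of $\mu$ conditioned on $[x]_j$.

**Theorem C (Hochman [9, Theorem 2.7]).** *For every $\varepsilon>0$ and integer $m'\ge1$ there is $\delta>0$ such that the following holds for all large $m$. Let $\mu,\nu$ be probability measures on $[0,1]$ with $H(\mu*\nu;m)<H(\mu;m)+\delta m$. Then there are disjoint sets $\mathcal I,\mathcal J\subset\{1,\dots,m\}$ with $|\mathcal I\cup\mathcal J|>(1-\varepsilon)m$ such that*
$$\mu\{x:e_{j,m'}(\mu,x)>1-\varepsilon\}>1-\varepsilon\quad(j\in\mathcal I),$$
$$\nu\{x:e_{j,m'}(\nu,x)<\varepsilon\}>1-\varepsilon\quad(j\in\mathcal J).$$

## References

[1] Bourgain, J. *On the Furstenberg measure and density of states for the Anderson–Bernoulli model at small disorder*, J. Anal. Math. **117** (2012) 273–295.

[2] Bourgain, J. *An application of group expansion to the Anderson–Bernoulli model*, Geom. Funct. Anal. **24** (2014) 49–62.

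[3] Bucaj, V., Damanik, D., Fillman, J., Gerbuz, V., VandenBoom, T., Wang, F. and Zhang, Z. *Localization for the one-dimensional Anderson model via positivity and large deviations for the Lyapunov exponent*, Trans. Amer. Math. Soc. **372** (2019) 3619–3667.

[4] Carmona, R., Klein, A. and Martinelli, F. *Anderson localization for Bernoulli and other singular potentials*, Comm. Math. Phys. **108** (1987) 41–66.

[5] Damanik, D. and Fillman, J. *One-dimensional ergodic Schrödinger operators I. General theory*, Amer. Math. Soc. (2022).

[6] Damanik, D. and Gorodetski, A. *The density of states measure of the weakly coupled Fibonacci Hamiltonian*, Geom. Funct. Anal. **22** (2012) 976–989.

[7] Gorodetski, A. and Kleptsyn, V. *Parametric Furstenberg theorem on random products of $SL(2,\mathbb R)$ matrices*, Adv. Math. **378** (2021) 107522.

[8] Grillenberger, C. *Constructions of strictly ergodic systems I. Given entropy*, Z. Wahrsch. Verw. Gebiete **25** (1973) 323–334.

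[9] Hochman, M. *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. **180** (2014) 773–822.

[10] Hochman, M. and Shmerkin, P. *Local entropy averages and projections of fractal measures*, Ann. of Math. **175** (2012) 1001–1059.

[11] Hochman, M. and Solomyak, B. *On the dimension of Furstenberg measure for $SL_2(\mathbb R)$ random matrix products*, Invent. Math. **210** (2017) 815–875.

[12] Jitomirskaya, S. and Zhu, X. *Large deviations of the Lyapunov exponent and localization for the 1D Anderson model*, Comm. Math. Phys. **370** (2019) 311–324.

[13] Jordan, T. and Rapaport, A. *Dimension of ergodic measures projected onto self-similar sets with overlaps*, Proc. London Math. Soc. **122** (2021) 191–206.

[14] Levin, B. Ya. *Distribution of zeros of entire functions*, Amer. Math. Soc. (1964).

[15] Martinelli, F. and Micheli, L. *On the large-coupling-constant behavior of the Liapunov exponent in a binary alloy*, J. Stat. Phys. **48** (1987) 1–18.

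[16] OpenAI. *The entropy-rate dimension formula for self-similar measures on the line*, preprint (2026), github.com/openai/math.

[17] Ransford, T. *Potential theory in the complex plane*, Cambridge Univ. Press (1995).

[18] Simon, B. *Equilibrium measures and capacities in spectral theory*, Inverse Probl. Imaging **1** (2007) 713–772.

[19] Simon, B. and Taylor, M. *Harmonic analysis on $SL(2,\mathbb R)$ and smoothness of the density of states in the one-dimensional Anderson model*, Comm. Math. Phys. **101** (1985) 1–19.
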